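# Simple ℤ-graded Lie superalgebras of growth one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the graded-simple complex Lie superalgebras $L=\bigoplus_{m\in\mathbb Z}L_m$ with $\dim L_m$ bounded. No Virasoro subalgebra, existence of roots, or finite generation is assumed. This extends Mathieu's 1986 theorem to superalgebras. It also settles the Kac–van de Leur conjecture as formulated by Martínez, Mathieu and Zelmanov: in that formulation the conjectured list lacks exactly one family.

## 1. Introduction

A $\mathbb Z$-graded space has *finite width*, or growth at most one, if the dimensions of its components are bounded.

**Previous results.** Mathieu classified graded-simple Lie algebras of finite width [M1], and later those of polynomial growth [M2]. For superalgebras the expected answer consists of finite-dimensional, loop, vectorial and superconformal algebras. Its completeness is listed as an open problem in [BKLS]. The known cases include finite dimension [K1], finite depth [K2] and contragredient superalgebras [HS]. The Jordan analogue in finite width is [KMZ].

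Kac and van de Leur [KL] conjectured a list of the algebras containing $\mathrm{Vir}=\operatorname{Der}\mathbb C[t^{\pm1}]$, and Cheng and Kac [ChK] added $CK(6)$. Building on [FK] and [B], Chen, Liu and Yang [CLY] recently proved this conjecture. They assume that $t\partial_t\in\mathrm{Vir}$ acts diagonally, with bounded multiplicities and spectrum in finitely many cosets of $\mathbb Z$. The formulation in [MMZ] and [MZZ] is wider. It asks only for simplicity, a grading of finite width, and a copy of Vir.

**Notation.** Let $W(n)=\operatorname{Der}\mathbb C[t^{\pm1},\xi_1,\dots,\xi_n]$, and normalize the divergence by $\operatorname{div}(t\partial_t)=0$.

- $S(n;\gamma)$ is the derived algebra of $\{X\in W(n):\operatorname{div}(t^\gamma X)=0\}$, for $n\ge2$ and $\gamma\in\mathbb C$.
- $K(n)$ and $K^{(2)}(n)$ are the derived algebras of the Ramond contact algebra and of its twist by $\xi_n\mapsto-\xi_n$. For odd $n$ the twist is the Neveu–Schwarz form.
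- For even $n\ge2$ we put $\theta=\xi_1\cdots\xi_n$ and $\widetilde S(n)=(1-\theta)S(n;0)\subset W(n)$.

**Theorem A.** *A graded-simple complex Lie superalgebra of finite width is isomorphic, as a Lie superalgebra, to one of the following:*

1. *a finite-dimensional simple Lie superalgebra;*
2. *a loop algebra, possibly twisted, of such a superalgebra;*
3. *one of the simple algebras $W(1|n)$, $S(1|n)$, $K(1|n)$, $E(1|6)$ of polynomial vector fields in one even variable;*
4. *one of $W(n)$, $S(n;\gamma)$, $K(n)$, $K^{(2)}(n)$, $CK(6)$, $\widetilde S(n)$.*

**Corollary B.** *The simple $\mathbb Z$-graded Lie superalgebras of finite width that contain Vir, as a graded subalgebra or not, are exactly those in (4). The algebra $\widetilde S(n)$ is not isomorphic to any member of the other five families.*

So the list conjectured in [MMZ, MZZ] becomes correct exactly when $\widetilde S(n)$ is added. This family is the version on the cylinder of the conformal superalgebra $\widetilde S_n$ of [FK]. It is absent from [CLY] because $t\partial_t\in\mathrm{Vir}$ is never diagonalizable on it.

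The main step uses no classification theorem.

**Theorem C.** *Every graded-simple complex Lie superalgebra of finite width has a proper subalgebra of finite codimension.*

Theorem A is deduced from Theorem C using results of Kac and Cantarini–Kac, recalled in §6, and the known simplicity of the classical superconformal algebras. Reduction to a subalgebra of finite codimension is a strategy of [M2]. Our use of traces is in the spirit of Zhu's recursion [Z] and Mathieu's coherent families [M3]. Growth greater than one is not treated.

**Conventions.** Throughout, $L$ is graded-simple with $\dim L_m\le d$, and $G=L_{\bar0}$. We write $D$ for the degree derivation, $\hat L=\mathbb CD\ltimes L$ and $\hat G=\mathbb CD\ltimes G$.

"Almost all" means all but finitely many. A function of $m\in\mathbb Z$ is *quasi-polynomial* (*quasi-rational*) of period $q$ if it is polynomial (rational) on each class mod $q$.

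A functional $p$ on $L$ has *finite rank* if the form $p([x,y])$ has finite rank. Its parity components then have finite rank too. If $p\neq0$ is parity-homogeneous of finite rank, its stabilizer $\{x:p([x,L])=0\}$ is a proper subalgebra of finite codimension.

We use three standard facts about modules with finite-dimensional components over a graded associative algebra $A$.

- A graded-simple module $N$ is determined by any nonzero $A_0$-module $N_m$.
- A graded ideal acting nontrivially on $N$ maps onto every $\operatorname{Hom}(N_i,N_j)$.
- Each $A_0$-composition factor of a component of a module comes from a graded-simple subquotient.

## 2. Traces

Let $\mathfrak g$ be a Lie superalgebra of finite width over an algebraically closed field $k$ of characteristic zero, containing its degree derivation $D$. Modules $M$ are graded of finite width, and $D$ acts on $M_m$ as $m+\text{const}$.

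Fix a Cartan subalgebra $\mathfrak h$ of the even part of $\mathfrak g_0$. Superscripts denote generalized $\mathfrak h$-weight spaces. Each lies in a single degree, and the even part of $\mathfrak g^0$ is $\mathfrak h$.

A *letter* is a parity-homogeneous element of some $\mathfrak g^\alpha$. A *word* is a product of letters in $U(\mathfrak g)$. A *contraction* of a word is obtained by replacing two letters by their bracket and reordering.

For an even word $u$ of weight zero, put $f_u(\gamma)=\operatorname{tr}(u|M^\gamma)$. All other words of degree zero have trace zero on $M_m$. Put $(T_\alpha f)(\gamma)=f(\gamma+\alpha)$.

Reordering changes a word by a sign and a combination of contractions. Moving a letter $x$ of weight $\alpha$ once around the trace therefore gives
$$\big(T_\alpha-(-1)^{|x|}\big)f_u\in\operatorname{span}\{f_{u'},\,T_\alpha f_{u'}:u'\text{ a contraction of }u\}.\tag{1}$$
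For $h_i\in\mathfrak h$, Lie's theorem gives
$$f_{h_1\cdots h_\ell}(\gamma)=\dim M^\gamma\cdot\gamma(h_1)\cdots\gamma(h_\ell).\tag{2}$$

**Lemma 2.1.** *Let $u$ be a word of degree zero.*

*(a) Suppose $\deg\alpha>0$ and $\dim M^{\gamma+\alpha}=\dim M^\gamma$ whenever $\deg\gamma\ge m_0$. Then $\operatorname{tr}(u|M_m)$ is quasi-polynomial for $m\ge m_0$.*

*(b) Suppose $u$ has a letter in an ideal $\mathfrak r$, and all weights of $M$ vanish on $\mathfrak r\cap\mathfrak h$. Then $\operatorname{tr}(u|M_m)$ is quasi-polynomial on $\mathbb Z$.*

*In both cases the degree is bounded in terms of the length of $u$.*

*Proof.* We show by induction on the length that, in the stated range, $f_u$ is killed by a product of operators $T_\beta\pm1$ with $\deg\beta>0$. The number of factors is bounded in terms of the length.

If all letters lie in $\mathfrak h$, use (2). If some letter has nonzero degree, then some letter has positive degree, and we apply (1) to it. Otherwise apply (1) to a letter of degree zero outside $\mathfrak h$. The resulting operator is injective on functions with finite support in each degree, so it can be cancelled. In (b), contractions still have a letter in $\mathfrak r$.

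Summing over the weights of degree $m$ gives a linear recurrence whose characteristic roots are roots of unity. ∎

**Lemma 2.2.** *For the $\hat L$-module $L$ and a word $u$ of length $\ell$, we have $|f_u(\gamma)|\le C_u(1+\|\gamma\|)^\ell$.*

*Proof.* Induct on $\ell$, using (2) for words in $\mathfrak h$. Otherwise iterate (1) for a letter of weight $\alpha$ outside $\mathfrak h$.

If $\deg\alpha\ne0$, then $O(1+\|\gamma\|)$ steps lead into a fixed finite range of degrees, which contains finitely many weights. If $\deg\alpha=0$ and $\alpha\neq0$, at most $d$ steps leave the set of weights. If $\alpha=0$, the letter is odd and (1) expresses $2f_u$ through contractions. ∎

## 3. Two finiteness lemmas

**Lemma 3.1.** *The $G$-module $L_{\bar1}$ is finitely generated.*

*Proof.* Assume $L_{\bar1}\ne0$. Then $G=[L_{\bar1},L_{\bar1}]$ by graded simplicity.

First we show that some nonempty degree-zero word $u$ in $G$ is not nilpotent on some $L_m$. Suppose not. Apply (1) repeatedly to odd letters. The trace on $L_m$ of any nonempty degree-zero word in $L$ is then killed by a product of operators $T_j+1$. Hence it is a sum of terms $\zeta^mp(m)$ with roots of unity $\zeta\ne1$.

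By graded simplicity, some even combination $a$ of such words has an eigenvalue $1$. By Newton's identities there are $q$ and polynomials $P_j$ with
$$\det(1-Xa|L_m)=P_j(m,X)\qquad(m\equiv j\bmod q).$$
No $\operatorname{tr}(a^n|L_m)$ has a term with $\zeta=1$, so $\sum_j\log P_j(z,X)=0$. Thus $\prod_jP_j=1$, and every $P_j=1$. This contradicts the choice of $a$.

Now choose a finitely generated graded $G$-submodule $X\subset L_{\bar1}$ such that $H=[X,X]$ contains the letters of $u$. The Jacobi identity shows that $[H,L]$ lies in the subalgebra $H+X$. Let $C_n=(\operatorname{ad}H)^nL$, and let $R_n$ be the subalgebra generated by $C_n$.

Take $z\in L$, $c\in C_n$ and a word $w$ of length $2n$ in $H$. Then $[z,wc]$ is a sum of terms $\pm w'[w''z,c]$, where the lengths of $w'$ and $w''$ add up to $2n$. One of them is at least $n$. Hence $[L,C_{3n}]\subset R_n$, and so $[L,R_{3n}]\subset R_n$.

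Therefore $\bigcap R_n$ is a graded ideal contained in $H+X$. It contains $\bigcap u^nL_m\ne0$. So $X=L_{\bar1}$. ∎

**Lemma 3.2.** *Let $\mathfrak g'\subset\mathfrak g$ be a finitely generated graded subalgebra.*

*(a) There is a finitely generated graded $\mathfrak g'$-submodule $E\subset\mathfrak g$ such that $\mathfrak g/E$ is locally finite.*

*(b) Let $N$ be a graded-simple $\mathfrak g$-module that is not locally finite over $\mathfrak g'$. Then for some finitely generated graded $\mathfrak g''\supset\mathfrak g'$, the module $N$ has no nonzero finite-dimensional graded $\mathfrak g''$-submodule.*

*Proof.* (a) Let $\mathfrak g'$ be generated in degrees of absolute value at most $s$. The support of an infinite-dimensional cyclic graded module meets every interval of $s$ integers on some half-line. By finite width, we can factor such submodules out of $\mathfrak g$ only finitely many times.

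(b) Let $\mathfrak g''$ be generated by $\mathfrak g'$ and $E$. Let $Y$ be the largest graded $\mathfrak g''$-submodule of $N$ that is locally finite over $\mathfrak g'$. Then $Y+\mathfrak gY$ is a $\mathfrak g''$-submodule, and $(Y+\mathfrak gY)/Y$ is a quotient of $(\mathfrak g/\mathfrak g'')\otimes Y$. Local finiteness over a finitely generated algebra is preserved by extensions. Hence $\mathfrak gY\subset Y$, and so $Y=0$. ∎

## 4. Polynomial models

**Proposition 4.1.** *Let $N$ be a $\mathfrak g$-module that is graded-simple with parity disregarded, and let $A$ be the image of $U(\mathfrak g)$ in $\operatorname{End}N$. Assume the following.*

- **(P1)** *There are a homogeneous $a_0\in A\setminus\{0\}$ and $m_0\ge-\infty$ with this property. For all words $u,u'$ with $\deg(ua_0u')=0$, the trace $\operatorname{tr}(ua_0u'|N_m)$ is quasi-polynomial for $m\ge m_0$, of degree bounded in terms of the lengths of $u,u'$.*
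- **(P2)** *For some finitely generated graded $\mathfrak g'\subset\mathfrak g$, some graded-simple $\mathfrak g'$-subquotient of $N$ is unbounded above.*
- **(P3)** *The degrees in which $\mathfrak g$ acts nontrivially meet every interval of some fixed length.*

*Then there are $q\geq1$ and a graded $A$-module $F$, with $F_m=k^{\delta(m)}$ and $\delta$ of period $q$, such that:*

*(a) homogeneous elements of $\mathfrak g$ act by matrices that are quasi-polynomial in $m$, of period $q$ and uniformly bounded degree;*

*(b) for each $l$, the map $A_l\to\operatorname{Hom}(F_m,F_{m+l})$ is onto for almost all $m$;*

*(c) $N\cong F'/F''$ for graded submodules of $F$, and if $N$ is unbounded below, then $F''$ and $F/F'$ are finite-dimensional.*

*Proof.* Put $I=Aa_0A$. Apply Lemma 3.2(b) to $N$ and to its graded dual, obtaining one $\mathfrak g''$ that serves for both. Choose homogeneous generators of $\mathfrak g''$ that include generators of $\mathfrak g'$, with degrees in $[-s,s]$. We replace $q$ by a multiple finitely many times below.

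*Step 1: rank-one idempotents.* Among the intervals $J$ of $s$ integers $\ge m_0$, choose one that maximizes $\sum_{j\in J}\dim N_j$. For $i,j\in J$, choose elements of $I$ that give a basis of $\operatorname{Hom}(N_i,N_j)$.

On the translate $J+n$, their Gram determinants for the trace pairing are quasi-polynomial in $n\geq0$, and nonzero at $n=0$. So they are nonzero for all large $n\in q\mathbb Z$, for a suitable $q>s$. By maximality, the chosen elements still give bases on these translates. We call the translates *windows*.

Fix $i\in J$ with $N_i\ne0$, and put $P=i+q\mathbb Z$. We may assume that the structure constants of our basis of $\operatorname{End}N_n$ are rational in large $n\in P$. They define a central simple $k(z)$-algebra, which splits by Tsen's theorem. Hence some combination of the basis elements, with coefficients rational in $n$, is a rank-one idempotent $e_n\in\operatorname{End}N_n$ for all large $n\in P$.

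*Step 2: a quasi-rational model.* A generator of $\mathfrak g''$ cannot jump over a window. Consider the vectors between two consecutive windows that no word in the generators carries to a nonzero vector of a window. They span a finite-dimensional $\mathfrak g''$-submodule, which must be zero. The same holds in the graded dual. The space between two windows has bounded dimension, so words of bounded length suffice.

Thus there is a finite set $T$ of homogeneous elements of $A$ with the following property. For large $m$, the space $N_m$ is spanned by the images of the maps $ue_n$, and is separated by the maps $e_nu$, where $u\in T$ and $n\in P$.

By (P2), there are words in the generators acting nontrivially from each distant window to the next, and back. Passing to subwords, we may assume that they stay between the two windows. We may then again bound their lengths. After enlarging $T$, for each large $n\in P$ there are $u,u'\in T$ with
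$$\operatorname{tr}(e_nu'e_{n+q}ue_n)\ne0.$$
These traces are quasi-rational, so we can choose $u,u'$ periodically in $n$.

Choose vectors $v_n$ spanning $e_nN_n$ with $v_{n+q}=e_{n+q}uv_n$. For $a\in A_l$ with $q\mid l$, the coefficient of $v_{n+l}$ in $e_{n+l}av_n$ is quasi-rational. To see this, return to degree $n$ along the chosen $u$'s or $u'$'s and take the trace.

Now choose a maximal nonzero Gram minor on each residue class. This gives bases of the $N_m$, for large $m$, with two properties. The dimension $\delta(m)=\dim N_m$ is periodic, and each homogeneous $a\in A$ has an eventually quasi-rational matrix.

Let $\mathfrak g_1\ni D$ be a finitely generated graded subalgebra containing all letters used so far. The construction also gives:

$(*)$ For each $l$, finitely many elements of $I_l$ coming from $U(\mathfrak g_1)$ span $\operatorname{Hom}(N_m,N_{m+l})$ for all large $m$.

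*Step 3: a common period.* Take $E$ from Lemma 3.2(a) for $\mathfrak g_1$. We may assume that $\delta$, $\mathfrak g_1$ and $E$ have period $q$.

Let $Q$ be the graded ring of operators with quasi-rational matrices of period $q$, where operators that agree in large degrees are identified. Let $t\in Q$ be the shift by $q$, and let $\Delta$ be the skew field generated by $D$ and $t$. Then $Q$ acts faithfully and $\Delta$-linearly on a finite-dimensional right $\Delta$-space $V$.

Let $\mathfrak g_1^-$ be the negative part of $\mathfrak g_1$. By $(*)$ and the PBW theorem, $t^{-1}\in Q\mathfrak g_1^-$. Hence no nonzero vector of $V$ is killed by $\mathfrak g_1^-$.

Each $x\in\mathfrak g$ acts as a unique finite sum $\sum x_\zeta\zeta^m$ with $x_\zeta\in Q$. Here $\zeta$ runs over representatives of the roots of unity modulo the $q$-th roots of unity. The map $x\mapsto x_\zeta\zeta^m$ is $\mathfrak g_1$-equivariant, and it kills $E$ if $\zeta^q\ne1$.

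If such a map is nonzero, its image is locally finite. A lowest vector in the image gives $0\ne b\in Q$ with
$$yb=\pm\zeta^{\deg y}\,by\qquad\text{for all homogeneous }y\in\mathfrak g_1^-.$$
We show that this is possible for only finitely many $\zeta$.

The $(\mathfrak g_1^-,\Delta)$-bimodule $V$ has finitely many composition factors. For each nontrivial factor, Levitzki's theorem provides a nonempty product of homogeneous elements of $\mathfrak g_1^-$ that is not nilpotent on it. Fix such a product, and square it to remove signs.

Take a simple sub-bimodule $V'\subset bV$. It is nontrivial; let $a$ be the product fixed for it. Then $a|V'$ is similar to $\zeta^{\deg a}a|V''$ for some composition factor $V''$.

Compare the Dieudonné determinants of the invertible Fitting components, and apply the leading-coefficient homomorphism $\Delta^\times\to k^\times$. If these components have dimension $n\geq1$, then $\zeta^{n\deg a}$ is determined by the pair $(V',V'')$. So only finitely many $\zeta$ occur, and we may assume that all of $A$ has period $q$.

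*Step 4: removing poles.* Let $R_{a,j}$ be the rational matrix of $a$ on the class of $j$. Then $A$ acts on
$$\mathcal F=\bigoplus_{j\in\mathbb Z}k(z)^{\delta(j)}$$
by the matrices $R_{a,j}(z+j)$. It commutes with the map $\tau:\mathcal F_j\to\mathcal F_{j+q}$ given by $w(z)\mapsto w(z+q)$.

For $c\in k$, let $O_c$ be the local ring of $k[z]$ at $c$. Fix a nonzero homogeneous $v\in\mathcal F$. By $(*)$, and because traces of elements of $I_0$ are polynomials, every component of $\Lambda(c)=O_cAv$ is an $O_c$-lattice.

By $(*)$ there is also a finite set $Z\subset k$ with the following property. If $c+j\notin Z$ and $|l|\le q$, then $O_cA$ induces every map between the standard lattices of $\mathcal F_j$ and $\mathcal F_{j+l}$.

Consequently the standard lattice is $A$-stable when $c\notin Z+\mathbb Z$. For arbitrary $c$, rescale $\Lambda(c)$ so that its $j$-th component is standard for $j\ll0$. For $j\gg0$ it is then $(z-c)^{n(c)}$ times the standard lattice.

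Choose representatives $c_i$ of $(Z+\mathbb Z)/q\mathbb Z$, and put $r=\prod(z-c_i)^{n(c_i)}$. Prescribe the lattice $(r\tau)^n\Lambda(c_i)$ at the point $c_i-nq$, for $n\in\mathbb Z$. Prescribe the standard lattice at all other points. For fixed $j$, almost all of these lattices are standard in degree $j$.

They therefore define $A$-stable $k[z]$-lattices $\Lambda_j$ with $r\tau\Lambda_j=\Lambda_{j+q}$. In bases compatible with $r\tau$, the action from degree $j$ is polynomial in $z+j$ on each class mod $q$. Put $F=\Lambda/z\Lambda$. The property of $Z$ gives (b).

For large $m$, the $I_0$-modules $F_m$ and $N_m$ are simple or zero and have equal traces. So $N\cong F'/F''$ with $F''$ bounded above. By (b), a graded submodule of $F$ is either zero or everything in very negative degrees. This proves (c).

*Step 5: bounded degree.* Let $x\in\mathfrak g$ be homogeneous. By (P3), choose a homogeneous $y\in\mathfrak g$ acting nontrivially, with $|\deg x+\deg y|$ bounded independently of $x$.

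By $(*)$, and since $D\in A$, there are elements of $I$ that act on a given residue class as a nonzero polynomial times a given matrix unit. Choose an entry of $x$ and a nonzero entry of $y$. Then for some $b,b'$ from a fixed finite subset of $I$, the trace of $b'ybx$ on a suitable class is the product of these two entries and two nonzero polynomials. By (P1), its degree is bounded independently of $x$. This proves (a). ∎

**Consequence.** The quasi-polynomial functionals $\lambda$ of period $q$ separate the points of $F$. By (a), each of them satisfies
$$\dim\{\lambda\circ x:x\in\mathfrak g\}<\infty.\tag{3}$$
If $N$ is unbounded below, then by (c) one of them induces a nonzero functional on $N$.

**Parity.** A graded-simple supermodule may decompose when parity is disregarded. In that case it has an odd endomorphism $J$ of degree zero with $J^2=1$. We then adjoin $J$ and $1$ to $\mathfrak g$, which restores simplicity. Lemma 2.1(a) applies equally to the enlarged algebra. We do this without further comment.

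## 5. Proof of Theorem C

If $L$ is bounded below or above, its positive or negative part is a proper subalgebra of finite codimension. So assume that $L$ is unbounded in both directions.

For $\beta\ne0$ put $\mathfrak h_\beta=[G^\beta,G^{-\beta}]$. Call $\beta$ *real* if $\beta(\mathfrak h_\beta)\ne0$.

### Case I: some string $\gamma+\mathbb Z\beta$ contains infinitely many weights of $L$ and does not vanish identically on $\mathfrak h_\beta$

Change the signs of $\beta$ and of the grading if necessary. We may then assume that $\deg\beta>0$, and that $\delta_j=\dim L^{\gamma+j\beta}$ is nonzero for infinitely many $j>0$.

Put $\eta=1$ if $\beta$ is real, and $\eta=0$ otherwise. Choose $x\in G^\beta$ and $y\in G^{-\beta}$ such that $(\gamma+j\beta)([x,y])=a+bj$ is a nonzero polynomial of degree $\eta$.

The function $f(j)=f_{xy}(\gamma+j\beta)$ satisfies
$$f(j+1)=f(j)-(a+bj)\delta_j,$$
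and it vanishes when $\delta_j=0$. Hence $\delta_j\ge1$ and $|f(j)|\ge cj^{1+\eta}$ for large $j$, with $c>0$.

The trace of $[x,y]$ vanishes on finite-dimensional modules. So any finite-dimensional simple $\langle x,y\rangle$-subquotient of the string meets a fixed finite range of $j$. There are only finitely many of these, so the string has an infinite-dimensional graded-simple subquotient. By Lemma 3.2(b), the support of $L$ cannot have two long gaps. Thus its gaps are bounded.

*A limit module.* Fix a nonprincipal ultrafilter on $\mathbb N$. For a complex sequence $(c_j)$ of polynomial growth, put
$$\operatorname{ord}(c_j)=\lim\frac{\log|c_j|}{\log j},$$
the limit being taken along the ultrafilter. These sequences, modulo those of order $-\infty$, form an algebraically closed valued field $\mathbb K$, Robinson's asymptotic field. Let $O=\{\operatorname{ord}\le0\}$, and let $\omega$ be the class of $(j)$.

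Define a functional $\phi$ on $U=U(\hat L)\otimes\mathbb K$ as follows. On even words of weight zero, $\phi(u)$ is the class of $(f_u(\gamma+j\beta))_j$. On other words it is zero. By Lemma 2.2, $\operatorname{ord}\phi(u)$ is at most the length of $u$.

Consider the module $U/\{u:\phi(Uu)=0\}$. Its components have dimension at most $d^2$, because the larger Gram minors vanish for every $j$. Its weights are $\gamma+\omega\beta+\nu$ with $\nu\in\mathfrak h^*$, and we label them by $\nu$.

A *lattice* means a graded $O$-submodule that spans the module, with each component contained in a finitely generated $O$-module. Call a lattice $\Lambda$ *admissible* if $\hat L\Lambda\subset\omega\Lambda$. The words of length $\ell$, multiplied by $\omega^{-\ell}$, span an admissible lattice.

We have $\phi((xy)^n)=\sum\mu_i^n$, where the $\mu_i\in\mathbb K$ are the classes of the eigenvalues of $xy$ on $L^{\gamma+j\beta}$. One of them, $\mu$, has $\operatorname{ord}\mu\ge1+\eta$. Choose a graded-simple subquotient $M$ such that $\mu$ is an eigenvalue of $xy$ on $M^0$. It inherits an admissible lattice $\Lambda$.

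**Claim.** *For $i=1$ or $2$, some element of $G^{i\beta}$ is injective on $M$, or some element of $G^{-i\beta}$ is surjective on $M$.*

Suppose not, and let $\sigma^3=\omega$. For $i\ge3$, the spaces $\sigma^{-i}G^{\pm i\beta}$ preserve every admissible lattice.

Let $X$ run first through $\sigma^{-2}$ times a basis of $G^{2\beta}$, and then through $\sigma^{-1}$ times a basis of $G^\beta$. Starting with $\Lambda$, replace the current lattice $\Lambda'$ at each stage by
$$\{w:X^nw\in\Lambda'\text{ for all }n\ge0\}.$$
The formula
$$X^nz=\sum_l\binom nl\big((\operatorname{ad}X)^lz\big)X^{n-l}$$
shows that admissibility and the invariances already obtained are preserved. The new $O$-module is nonzero because $X$ has a kernel. Its span is a submodule, so it spans $M$. We end with a lattice $\Lambda^+\subset\Lambda$ stable under $\sigma^{-1}G^\beta$.

Dually, use $\sigma^{-2}G^{-2\beta}$ and $\sigma^{-1}G^{-\beta}$, and replace $\Lambda'$ by $\sum_nX^n\Lambda'$. A nonzero homogeneous functional killing $XM$ is bounded on this sum. The bounded homogeneous functionals span a submodule of the graded dual. So all homogeneous functionals are bounded, and the sum is a lattice. We end with a lattice $\Lambda^-\supset\Lambda$ stable under $\sigma^{-1}G^{-\beta}$.

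The eigenvalues of $\mathfrak h_\beta$ on $M^0$ have order at most $\eta$. By triangularizing and rescaling a basis, we find a lattice $\Lambda^0\subset M^0\cap\Lambda^+$ stable under $\omega^{-\eta}\mathfrak h_\beta$.

Reorder $(xy)^n$ as a complex combination of products $u^-u^+u^0$. Here the three factors are products of at most $n$ elements of $G^{-\beta}$, $G^\beta$ and $\mathfrak h_\beta$ respectively. It follows that
$$(xy)^n\Lambda^0\subset\sigma^{2n}\omega^{\eta n}\Lambda^-.$$
Hence $\operatorname{ord}\mu\le\frac23+\eta$. This contradiction proves the Claim.

Put $\alpha=i\beta$. By the Claim, $\dim M^{\nu+\alpha}\ge\dim M^\nu$ for all $\nu$. By finite width, there are finitely many $\alpha$-strings, and the dimensions along each are eventually constant. So Lemma 2.1(a) gives (P1) with $a_0=1$.

On $M^{j\beta}$ the eigenvalue of $[x,y]$ is $a+b(\omega+j)$. No nonempty finite sum of these eigenvalues is zero. Hence this string has no nonzero finite-dimensional graded $\langle x,y\rangle$-subquotient. It therefore has finite length, and (P2) follows.

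Finally, $L$ acts nontrivially on $M$, hence faithfully. Its support has bounded gaps, which gives (P3).

Apply Proposition 4.1. Choose $w\in F$ and a quasi-polynomial $\lambda$ such that $p(z)=\lambda(zw)$ is nonzero on $L$. By (3), the form $p([z,z'])$ has finite rank over $\mathbb K$.

The $\mathbb C$-algebra generated by $p(L)$ and the inverse of one nonzero value has countable dimension. It therefore has a homomorphism to $\mathbb C$. Composing $p$ with this homomorphism gives a nonzero complex functional of finite rank.

### Case II: there is no such string

Taking traces of $\mathfrak h_\beta$ on finite strings gives two facts. If $\beta$ is not real, all weights of $L$ vanish on $\mathfrak h_\beta$. If $\beta$ is real, all $\beta$-strings are finite, and every weight is proportional to $\beta$ on $\mathfrak h_\beta$.

For real $\beta$, the algebra $\mathfrak s=\bigoplus_j\hat G^{j\beta}$ is finite-dimensional. Its semisimple quotient has rank at most one. Since $\mathfrak h_\beta$ does not act nilpotently, that quotient is $\mathfrak{sl}_2$ with roots $\pm\beta$. Lift its coroot to $\beta^\vee\in\mathfrak h_\beta$. If $\gamma$ is a weight of an $\mathfrak s$-subquotient of $L$, then $n=\gamma(\beta^\vee)$ is an integer, and $\gamma-i\beta$ is a weight of that subquotient for all $i$ between $0$ and $n$.

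**Lemma 5.1.** *Let $\Gamma\subset\mathfrak h^*$ be a subgroup, and let $\mathfrak g=\bigoplus_{\beta\in\Gamma}\hat G^\beta$. Every infinite-dimensional graded-simple $\mathfrak g$-subquotient $N$ of $L$ satisfies (P1) with $m_0=-\infty$, and (P2).*

*Proof.* We induct on $\dim\mathbb C\Gamma$. Let $\Phi$ be the set of real $\beta\in\Gamma$ whose coroot is nonzero on some weight of $N$.

Put $X=\bigoplus_{\beta\notin\mathbb Z\Phi}\mathfrak g^\beta$. Then $\mathfrak r=X+[X,X]$ is an ideal, and the weights of $N$ vanish on $\mathfrak r\cap\mathfrak h$.

Suppose that $\mathfrak r$ acts nontrivially. Then Lemma 2.1(b) gives (P1). Some word with a letter in $\mathfrak r$ has a nonzero trace. Let $\mathfrak g'$ be generated by its letters and $\mathfrak h$. The word has a nonzero trace on some graded-simple $\mathfrak g'$-subquotient. That trace is again quasi-polynomial on $\mathbb Z$, which gives (P2).

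So assume $\mathfrak rN=0$. The weights of $N$ then lie in one coset of $\mathbb Z\Phi$. Call $\alpha\in\Phi$ *isolated* if $\alpha(\beta^\vee)=0$ for all $\beta\in\Phi$ not proportional to $\alpha$.

If $\alpha$ is not isolated, then $\alpha^\vee$ is bounded on the weights of $N$. Indeed, choose $\beta$ not proportional to $\alpha$ with $\alpha(\beta^\vee)\ne0$. Along an $\alpha$-string of length $n$, the values of $\beta^\vee$ are distinct integers. The $\beta$-strings through its points give at least $cn^2$ weights within $O(n)$ degrees. Finite width bounds $n$.

Let $\Phi'$ be the set of non-isolated roots, and let $\mathfrak h'$ be the real span of their coroots. The weights of $N$ have finitely many restrictions to $\mathfrak h'$. For each vertex of the convex hull of these restrictions, call the corresponding sum of weight spaces a *vertex space*.

Suppose that $\mathfrak h'\ne0$ and that some vertex space $N'$ is infinite-dimensional. It is the top generalized eigenspace of some $h\in\mathfrak h'$. By PBW, it is graded-simple over $\mathfrak g^\circ=\bigoplus_{\beta(h)=0}\mathfrak g^\beta$. Induction gives (P2), and an element $a_0'$ satisfying (P1) on $N'$.

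The projection $e$ onto $N'$ is a polynomial in $h$. For any word $u$, PBW shows that $eue$ acts on $N'$ as a combination of words in $\mathfrak g^\circ$ of no greater length. So $a_0=ea_0'$ satisfies (P1) on $N$.

It remains to exclude the case where $\mathfrak h'=0$ or all vertex spaces are finite-dimensional. The group generated by the reflections in $\Phi'$ then acts on the span of the weights through a finite group. For $\mathfrak h'\neq0$ this holds because it permutes the finitely many weights of vertex spaces, and every weight is a combination of these plus a functional vanishing on $\mathfrak h'$.

Averaging over this finite group kills every root in $\Phi'$. Hence no nonzero element of $\mathbb C\Phi'$ vanishes on $\mathfrak h'$.

Choose isolated roots $\alpha_1,\dots,\alpha_l$, one from each proportionality class. They vanish on $\mathfrak h'$ and satisfy $\alpha_i(\alpha_j^\vee)=2\delta_{ij}$. A weight $\gamma$ of $N$ is thus determined by $\gamma|_{\mathfrak h'}$ and the integers $n_i=\gamma(\alpha_i^\vee)$.

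Since $N$ is infinite-dimensional, some $n_i$ is unbounded. Move along the other isolated roots until the other coordinates lie in $\{0,1\}$. We obtain infinitely many weights in finitely many $\alpha_i$-strings, a contradiction. ∎

By Lemma 3.1, there is a graded-simple $G$-quotient $\pi:L_{\bar1}\to N$. If $L_{\bar1}=0$, take $N=L$ and $\pi=\mathrm{id}$ instead.

If $\dim N<\infty$, then $G+\ker\pi$ is the required subalgebra. Otherwise Lemma 5.1 applies.

Let $a\in A$ be nonzero and homogeneous. Some $b\in I$ gives a nonzero quasi-polynomial $\operatorname{tr}(ba|N_m)$. So $a$ is nonzero on $N_m$ for almost all $m$ in some residue class. In particular $N$ is unbounded below, and (P3) holds if $N=L$.

If $L_{\bar1}\ne0$, choose homogeneous odd $u,v$ such that $[u,v]$ acts nontrivially on $N$. For odd $w$, the Jacobi identity gives
$$[u,v]\pi(w)+[v,w]\pi(u)+[w,u]\pi(v)=0.$$
The first term can be made nonzero for almost every degree of $w$ in some residue class. Then $[v,w]$ or $[w,u]$ acts nontrivially. This gives (P3).

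Proposition 4.1 now yields a nonzero $\lambda\in N^*$ satisfying (3). The functional $\lambda\circ\pi$, extended by zero, has finite rank on $L$. This proves Theorem C. ∎

**Remark 5.2.** The proof shows more. Suppose $L$ has no proper *graded* subalgebra of finite codimension. Then $L$ is unbounded in both directions. Moreover the $\hat L$-module $L$ satisfies (P2), possibly after reversing the grading.

## 6. Proof of Theorem A

### 6.1. Loop algebras

The nonzero components $L_{m,\varepsilon}$, with $\varepsilon$ the parity, are simple modules over the even degree-zero part of $U(L)$. If for each $\varepsilon$ they are pairwise non-isomorphic, then all ideals are graded and $L$ is simple.

Otherwise the $L$-module $L$ has an even automorphism $t$ of degree $q>0$. Take $q$ minimal. The same argument shows that the finite-dimensional algebra $\mathfrak s=L/(t-1)L$ is simple. Then $L$ is the loop algebra of the $\mathbb Z/q$-graded algebra $\mathfrak s$.

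From now on, $L$ is simple and infinite-dimensional.

### 6.2. The completion

Let $P$ be a maximal proper subalgebra of finite codimension. Put
$$L_{(0)}=P,\qquad L_{(n+1)}=\{x\in L_{(n)}:[x,L]\subset L_{(n)}\}.$$
Then $L$ embeds densely in its linearly compact completion $S$.

*The algebra $S$ is simple.* We use Guillemin's argument [G]. The graded dual of $\operatorname{gr}S$ is a finitely generated module over the Noetherian algebra $\operatorname{Sym}(L/P)$. By maximality of $P$, a nonzero closed ideal $J$ maps onto $L/P$. So the annihilator of $\operatorname{gr}J$ is a submodule killed by $L/P$, and is finite-dimensional. Thus $J$ has finite codimension. Hence $J$ meets $L$, and $J=S$.

Kac [K2] classified the infinite-dimensional simple linearly compact Lie superalgebras. They form ten series and five exceptions, and consist of formal vector fields in $m\ge1$ even variables. In each case the even part acts on the underlying formal $m$-disc through an algebra containing one of the Cartan algebras $W_m,S_m,H_m,K_m$. For $m=1$ the action is through $W_1$, and the list is
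$$W(1|n)\ (n\ne1),\quad S(1|n)\ (n\ge2),\quad K(1|n)\ (n\ge1),\quad E(1|6),$$
with $W(1|1)\cong K(1|2)$.

In any finite subset of $G$, commutators of length at most $l$ span a space of dimension $O(l)$. By density, finitely many elements of $G$ have leading terms that generate the positive part of the polynomial Cartan algebra. That algebra has growth $l^m$. Hence $m=1$.

*The derivation $D$ extends continuously to $S$.* Consider the closure of $\{v+zDv:v\in L\}$ in $S[z]/(z^2)$. Since $S$ is simple, this closure is either the graph of a continuous derivation or everything.

In the second case, $v\mapsto e^{zD}v$ has dense image in $S[[z]]$, because $S$ is perfect. Then $G$ has dense image in $W_1[[z]]$. The leading terms $\partial_x$, $x^3\partial_x$, $z\partial_x$ generate an algebra of quadratic growth, a contradiction.

### 6.3. Facts about $S$

Write $\partial=\partial_x$ and $E=\sum\xi_i\partial_{\xi_i}$. We use the following facts from [K2], [CK1, Theorem 1.7 and Proposition 1.8] and [CK2, Proposition 2.1 and Table 1].

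- The degrees $\deg x=2$, $\deg\xi_i=1$ give $S=\prod_{j\ge-2}S_j$, where $S_j$ has the parity of $j$ and $S_{-2}=\mathbb C\partial$. The map $\operatorname{ad}\partial$ is onto, and its kernel has finite dimension $r$.
- The even continuous derivations form $S_{\bar0}\rtimes\mathfrak o$, where $\mathfrak o$ commutes with $\partial$. We have $\mathfrak o=0$ unless $S=S(1|n)$. For $n\ge3$, it is spanned by $E$ and, if $n$ is even, $\theta\partial$. For $n=2$, it is a copy of $\mathfrak{sl}_2$ containing both.
- Every torus of $\operatorname{Der}S$ is conjugate into the standard diagonal torus.
- $\operatorname{Aut}S$ is the semidirect product of a pro-unipotent group and $\mathbb C^\times\cdot H$. Here $\mathbb C^\times$ is the grading torus, and $H$ is the stabilizer of $\partial$ in the reductive factor.
- The group $H$ is $GL_n$ for $W(1|n)$ and for $S(1|n)$ with $n\ge3$. It is $SO_4$ for $S(1|2)$, $O_n$ for $K(1|n)$, and $SO_6$ for $E(1|6)$.

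Call an even derivation *transversal* if its component in $S_{-2}$ is nonzero. Considering leading terms shows that the continuous dual $S^*$ is then free of rank $r$ over the polynomial ring in that derivation. Also, such a derivation preserves no proper open subspace.

Suppose $D$ is not transversal. It preserves the filtration, and by density it is diagonalizable on the finite-dimensional quotients. So it is conjugate to $\kappa x\partial+\sum b_i\xi_i\partial_{\xi_i}$.

Since $D$ has infinitely many eigenvalues, $\kappa\ne0$. The eigenspaces are then finite-dimensional and consist of polynomial fields. By density $L$ contains all of them. This is case (3).

We may therefore assume that $D$ is transversal for every choice of $P$. Then $L$ has no proper graded subalgebra of finite codimension. Indeed, for $P$ containing such a subalgebra, its closure would be proper, open and $D$-stable.

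### 6.4. Recovering $L$ from $S$

Since $S^*$ is torsion-free over $\mathbb C[D]$, some letter $y\in G^\alpha$ of nonzero degree is transversal. The kernel of $\operatorname{ad}y$ is finite-dimensional. So $\dim L^{\gamma+\alpha}\ge\dim L^\gamma$ for almost all $\gamma$.

Hence there are finitely many $\alpha$-strings, and the dimensions are eventually constant at both ends of each. By Lemma 2.1(a) and Remark 5.2, Proposition 4.1 applies to $N=L$, after reversing the grading if necessary. In particular $L_m=F_m$ for almost all $m$.

*After doubling $q$, the parity operator $\Pi$ has a quasi-rational matrix of period $q$ in large degrees.* By Proposition 4.1(b), conjugation by $\Pi$ preserves the ring of such operators. By the Skolem–Noether theorem, on each class we can write $\Pi_m=\epsilon(m)R(m)$, with $R$ rational and $\epsilon$ scalar.

Both $\epsilon(m)^2$ and $\epsilon(m+q)/\epsilon(m)$ are rational. A rational function $f$ for which $f(z+q)/f(z)$ is a square is itself a square. So $\epsilon$ is a rational function times a sign, and this sign eventually has period $2q$.

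Let $\mathcal C$ be the space of functionals on $L$ that are quasi-rational of period $q$ in large degrees. It is stable under $L$, $D$ and $\Pi$, and under $c^D$ for $c^q=1$. Modulo the functionals that vanish in large degrees, it has dimension $\sum_{j\bmod q}\delta(j)$ over $\mathbb C(D)$.

By (3), $\mathcal C$ contains a nonzero parity-homogeneous functional of finite rank. Choose $P$ anew so that it contains the stabilizer of this functional. Then $S^*\subset\mathcal C$, because $S^*$ is generated by $(L/P)^*$.

Let $Z$ be the group of $q$-th roots of unity $c$ for which $c^D$ extends continuously to $S$, and let $e=|Z|$. Take one representative $c$ of each coset of $Z$. By Goursat's lemma, the corresponding maps $c^D$ embed $L$ densely in $S^{q/e}$. Thus $(S^*)^{q/e}\subset\mathcal C$.

No nonzero element of $(S^*)^{q/e}$ vanishes in all large degrees. By density, such elements form an $S^{q/e}$-submodule. If nonzero, it would contain a whole copy of $S^*$. Since $S^*$ is finitely generated over $\mathbb C[D]$, this would make $L$ bounded above. Therefore
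$$\sum_{j\bmod q}\delta(j)\ge rq/e.\tag{4}$$

Let $g\in\operatorname{Aut}S$ extend $\zeta^D$, where $\zeta=\exp(2\pi i/e)$. Put
$$B=\bigoplus_{m\in\mathbb Z}B_m,\qquad B_m=\{v\in S:Dv=mv,\ gv=\zeta^mv\}\supset L_m.$$
The eigenspaces of $g$ in $S^*$ are free $\mathbb C[D]$-modules. So $\dim B_m$ has period $e$, and its sum over one period is $r$.

By (4), $L_m=B_m$ for almost all $m$. The finite-dimensional $L$-module $B/L$ is trivial. Hence *$L$ is an ideal of $B$.*

### 6.5. Identifying $B$

Conjugate the finite-order element $g$ into $\mathbb C^\times\cdot H$. It commutes with the transversal derivation $D$, so it lies in $H$.

As in [FK], we put $D$ in normal form. Rescale so that $D=\partial+a+s_j+\cdots$, with $a\in\mathfrak o$, $s_j\in S_j$ and $j\ge0$. Choose a $g$-fixed $y\in S_{j+2}$ with $[\partial,y]=s_j$. Conjugation by $\exp\operatorname{ad}y$ removes $s_j$. Repeating, we reach $D=\partial+a$, with $a$ fixed by $g$.

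The centralizer of $a$ in $H$ is connected unless $H=O_n$. So we can write $g=g_0\exp(2\pi ib)$. Here $b\in\operatorname{Lie}H$ is semisimple and commutes with $D$ and $g_0$. The element $g_0$ is the identity, or a reflection when $S=K(1|n)$.

Put $D'=D/e-b$. Decomposing under $b$ gives
$$B=\bigoplus_{\nu}\{v:D'v=\nu v,\ g_0v=\exp(2\pi i\nu)v\}.$$
Apply the normal form to $(D',g_0)$. In type $S$, further conjugate the element of $\mathfrak o$ to $\gamma E$ or to $\theta\partial$. Three cases remain.

- **$D'=\partial$, in types $W$, $K$, $E$.** With $t=\exp x$, the algebra $B$ is $W(n)$, the Ramond contact algebra, its twist by $g_0$, or $CK(6)$.
- **$D'=\partial+\gamma E$, in type $S$.** In the coordinates $t=\exp x$ and $\exp(-\gamma x)\xi_i$, the volume form acquires a factor $t^{\gamma'}$. So $[B,B]=S(n;\gamma')$.
- **$D'=(1+\theta)\partial$, in type $S$ with $n$ even.** Put $x'=(1-\theta)x$, so that $D'=\partial_{x'}$. The algebra $S(1|n)$ consists of the divergence-free fields with no term $\theta\partial$. A field $X$ has this property exactly when $(1+\theta)X$ has it in the coordinates $(x',\xi)$. With $t=\exp x'$, we get $B=\widetilde S(n)$.

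In the first two cases $[B,B]$ is simple by [KL, ChK]. In the third case, the finite filtration by degree in $\xi$ has associated graded algebra $S(n;0)$. That algebra is simple, so $B$ is simple.

Since $L$ is a perfect ideal of $B$, we conclude that $L=[B,B]$. This proves Theorem A. ∎

## 7. Proof of Corollary B

The algebras in (1) and (2) are residually finite-dimensional, so they do not contain Vir. In (3), the even part maps to $\operatorname{Der}\mathbb C[x]$ with residually finite-dimensional kernel. Comparing degrees shows that no element of $\operatorname{Der}\mathbb C[x]$ has every integer as an eigenvalue. So these algebras do not contain Vir either.

The five classical families in (4) contain Vir. Realize $V=\widetilde S(n)$ as
$$V=\bigoplus_{m\in\mathbb Z}\ker\big(\operatorname{ad}(\partial+\theta\partial)-m\big)\subset S(1|n).$$
The fields $f\partial+\frac1nf'E$, with $f=\exp(mx)$, commute with $\theta\partial$. They span a graded copy of Vir in $V$.

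Every classical algebra in (4) has an ad-diagonalizable even element with finite-dimensional eigenspaces. We show that $V$ has no such element $h$.

The algebra $S(1|n)$ has $E$-degrees $-1,\dots,n-1$. The operator $\mathcal N=\operatorname{ad}(\theta\partial)$ is injective in $E$-degree $-1$ and zero in the other degrees. So $V_{\bar0}$ is graded by $E$. Its degree-zero part is $\mathrm{Vir}\ltimes\mathfrak{sl}_n[t^{\pm1}]$, where $t=\exp x$. The translation $\tau:x\mapsto x+2\pi i$ acts on $V$ as the nontrivial unipotent operator $1-2\pi i\mathcal N$.

Write $h=h_0+h_+$, with $h_0$ of $E$-degree zero and $h_+$ of positive $E$-degree. Then $\operatorname{ad}h_0$ is diagonalizable on $V_{\bar0}$. After conjugating by exponentials of elements of positive degree, we may assume $[h_0,h_+]=0$.

Now $\operatorname{ad}h_+$ is both nilpotent and diagonalizable on $V_{\bar0}$. So $h_+$ centralizes $\mathfrak{sl}_n$, which forces $h_+=0$.

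The image of $h$ in Vir is diagonalizable, so $h=c\partial+s$ with $s\in\mathfrak{sl}_n[t^{\pm1}]$. The quotient of $V_{\bar1}$ of $E$-degree $-1$ is $\mathbb C[t^{\pm1}]^n$. If $c=0$, the eigenspaces of $h$ on it are infinite-dimensional. So $c\ne0$.

Eigenvectors of $c\partial+s$ span this quotient. Their values at $x=0$ therefore span $\mathbb C^n$, and they are eigenvectors of the monodromy of the equation $(c\partial+s)w=0$. So this monodromy is semisimple.

A fundamental solution gives a linear change of the $\xi_i$ that takes $h$ to $c\partial$. It takes $\tau$ to a translation composed with the monodromy. Hence $\tau$ is semisimple on every eigenspace of $h$, and so on $V$. This contradicts $\tau=1-2\pi i\mathcal N\ne1$. ∎
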